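\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Xo}{X^{\circ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bA}{\mathbf{A}}
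\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\parc}{\operatorname{par\,c}}
\newcommand{\parch}{\operatorname{par\,ch}}

\begin{document}

\title[Cone metrics with irrational angles]
      {Complex hyperbolic cone metrics with irrational angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q20, 53C55; Secondary 14D07, 33C65, 14N05}
\keywords{Complex hyperbolic metrics, cone singularities, parabolic bundles,
Deligne--Mostow theory, varieties of minimal degree}

\begin{abstract}
We prove a converse to the construction of Deligne--Mostow and Thurston. Let \(\omega\) be
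a complex hyperbolic metric on a normal projective variety of dimension \(n\ge2\), with
cone angles \(2\pi\beta_i<2\pi\) along an arbitrary divisor. If four of the \(\beta_i\)
are linearly independent in \(\R/\Q\), then \(\omega\) is pulled back from Thurston's
metric on a moduli space of flat spheres with \(n+3\) cone points. The number four is
optimal. If just one \(\beta_i\) is irrational, we show that the angles can be deformed,
and that the resulting family is uniformized by Euler integrals.
\end{abstract}

\maketitle

\section{Introduction}

A compact K\"ahler--Einstein manifold of negative scalar curvature attains equality in the
Miyaoka--Yau inequality exactly when it is a ball quotient. De Borbon \cite{dB} has proved
the inequality for K\"ahler--Einstein metrics with arbitrary real cone angles below
\(2\pi\) along a simple normal crossing divisor. In negative curvature, the Chern--Weil
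integrand behind the inequality vanishes exactly for complex hyperbolic metrics. For real
angles such metrics need not come from lattices, and one would like to know what they are.

The basic examples are due to Deligne--Mostow \cite{DM} and Thurston \cite{Thurston}. Given
\(\mu\in(0,1)^{n+3}\) with \(\sum\mu_k=2\), the periods of \(\prod_k(z-p_k)^{-\mu_k}dz\)
define a complex hyperbolic metric \(\omega_\mu\) on the moduli space \(M_{0,n+3}\) of the
points \(p_k\). It has cone angle \(2\pi(1-\mu_k-\mu_l)\) along \(p_k=p_l\) whenever this
number is positive, and it is invariant under the group \(G_\mu\) of permutations that
preserve \(\mu\). Our main result, Theorem~C, says that all examples with sufficiently
irrational angles come from these.

Let \(X\) be a normal projective variety of dimension \(n\ge2\), let
\(D=\sum_{i=1}^ND_i\) be a reduced divisor, and let \(\omega\) be a complex hyperbolic
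metric with cone angle \(2\pi\beta_i\) along \(D_i\), where \(0<\beta_i<1\)
(Definition~\ref{def:cone}). Nothing is assumed about \(X\), \(D\) or \(\omega\) in
codimension two. Let \(\beta+W\subset\R^N\) be the smallest affine subspace defined over
\(\Q\) that contains \(\beta=(\beta_i)\), and put
\[
   r:=\dim W=\dim_\Q\Bigl(\Q+\sum_i\Q\beta_i\Bigr)\Big/\Q .
\]
We write \(\Gamma\) for the flat projective connection of \(\omega\).

\begin{theoremA}
For every small \(t\in W\) there is a unique complex hyperbolic metric with cone angles
\(2\pi(\beta_i+t_i)\) along the \(D_i\). Its projective connection is
\(\Gamma_t=\Gamma+A_t\), where \(A_t\) is linear in \(t\).
\end{theoremA}

In particular \(\Gamma_t\) is defined, and flat, for all \(t\in W_\C\).

\begin{theoremB}
Suppose that \(r\ge1\), and let \(m\in W\cap\Z^N\) be non-zero and sufficiently divisible.
There are a Zariski open set \(U\subset X\), a morphism
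\(w=\{w_0,\dots,w_n\}\) from \(U\) to the space \(\Conf\) of \((n+1)\)-element subsets of
\(\C^*\), and a local system \(\LL\) of holomorphic functions \(f(x,z)\) on
\(\{(x,z)\in U\times\C^*:z\notin w(x)\}\), with the following properties.
\begin{enumerate}
\item[(i)] The functions \(f\) have regular singularities in \(z\), and the monodromy of
\(\LL\) around each \(w_i\) is the identity on a hyperplane.
\item[(ii)] For all but countably many \(s\in\C\), the developing map of \(\Gamma_{sm}\)
has homogeneous coordinates \(\int z^{s-1}f(x,z)\,dz\), the integrals being taken over
cycles with coefficients in \(\LL\otimes z^s\).
\item[(iii)] The holonomy of \(\omega\) is trivial on the kernel of
\(\pi_1(U)\to\pi_1(\Conf)\).
\end{enumerate}
\end{theoremB}

\begin{theoremC}
Suppose that \(r\ge4\). Then there are weights \(\mu\in(0,1)^{n+3}\) with \(\sum\mu_k=2\)
and a dominant rational map \(f:X\dashrightarrow M_{0,n+3}/G_\mu\) such that
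\(\omega=f^*\omega_\mu\). Moreover \(r\le n+2\).
\end{theoremC}

\begin{theoremD}
The moduli space of a conic and three lines in \(\PP^2\) carries complex hyperbolic cone
metrics with \(n=r=3\) for which the conclusion of Theorem~C fails.
\end{theoremD}

Thus \(r\le n+2\) always holds, and \(\omega_\mu\) attains this bound for general, nearly
equal weights. Theorem~C applies to almost every member of a family in which the angles
depend on four or more real parameters. We do not classify the metrics with \(r\le3\).

\subsection*{Previous work}
The closest precedents for Theorem~C are the characterizations of Lauricella's
hypergeometric system by Terada \cite{Terada} and Deligne--Mostow \cite{DM2}. There the
base is given to be \(M_{0,n+3}\) and the behaviour along its boundary is prescribed; here
the base has to be found. Other complex hyperbolic structures with variable angles were
constructed by Couwenberg--Heckman--Looijenga \cite{CHL}, Heckman--Looijenga \cite{HL},
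Veech \cite{Veech} and Ghazouani--Pirio \cite{GP}. Panov \cite{Panov} and de Borbon--Panov
\cite{dBP} produce flat cone metrics from equality in the parabolic Bogomolov--Gieseker
inequality. The existence part of Theorem~A uses the same mechanism, which goes back to
Simpson \cite{Simpson} and Mochizuki \cite{Mochizuki}, applied to the Higgs bundle
considered in \cite[Theorem~C]{dB}.

Etingof--Varchenko \cite{EV} show that a family of connections with periodic monodromy has
shift operators, singular only along hyperplanes with rational normals.
Proposition~\ref{prop:shift} follows their argument. The Mellin correspondence between
difference and differential equations used for Theorem~B is classical; see \cite{LS}. The
residue argument of Section~\ref{ss:components} is the one behind the Horn uniformization
of Kapranov \cite{Kapranov} and Huh \cite{Huh}.

\subsection*{Outline}
Section~\ref{sec:background} fixes conventions and states the results we quote.
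In Section~\ref{sec:A} we prove Theorem~A, by moving parabolic weights and proving a
rigidity statement. Section~\ref{sec:spectral} studies \(\Gamma_t\) as \(t\to\infty\).
The limit is encoded in a projective variety of codimension \(n\) and degree \(n+1\),
equipped with a rational map to a torus. Theorem~B is deduced in Section~\ref{sec:B}.
In Section~\ref{sec:C} the classification of varieties of minimal degree produces a
projective line with \(n+3\) marked points, and this leads to Theorem~C.
The Veronese surface gives Theorem~D in Section~\ref{sec:D}.

\section{Background}\label{sec:background}

\subsection{Cone metrics}
Let \(X'\subset X\) be a Zariski open set, with complement of codimension at least two, on
which \(X\) and \(D\) are smooth. Put \(\Xo:=X'\setminus D\). We allow ourselves to remove
further subsets of codimension two from \(X'\). We write \(T\) for the tangent bundle.

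\begin{definition}\label{def:cone}
A \emph{complex hyperbolic metric with cone angles} \(2\pi\beta_i\) is a K\"ahler metric on
\(\Xo\) which is locally holomorphically isometric to the ball, and which near each point of
\(D_i\cap X'=\{z_1=0\}\) is uniformly equivalent to
\(g_{\beta_i}:=|z_1|^{2\beta_i-2}|dz_1|^2+\sum_{k\ge2}|dz_k|^2\).
\end{definition}

\begin{lemma}\label{lem:normal}
Let \(0<b\le1\), and let \(g\) be a complex hyperbolic metric on a polydisc minus
\(\{z_1=0\}\). Suppose that
\(C_\varepsilon^{-1}|z_1|^\varepsilon g_b\le g\le C_\varepsilon|z_1|^{-\varepsilon}g_b\)
for all \(\varepsilon>0\). Then, in suitable coordinates at the origin,
\((z_1^b,z_2,\dots,z_n)\) is a developing map for \(g\).
\end{lemma}

\begin{proof}
Radial paths have finite length, and the lengths of small meridians tend to zero. Hence the
developing map \(f\) has a limit at the origin, fixed by the holonomy. Move this limit to
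the centre of the ball and diagonalize the holonomy. As \(f\) is bounded,
\(f_k=z_1^{a_k}h_k\) with \(0\le a_k<1\) and \(h_k\) holomorphic.

If two of the \(a_k\) were non-zero, then \(f|_{z_1=0}\) would have rank at most \(n-2\).
Some constant vector tangent to the divisor would then have norm \(O(|z_1|^a)\), with
\(a>0\), along the \(z_1\)-axis. This is excluded, so we may assume that
\(a_2=\dots=a_n=0\). The Jacobian of \(f\) has modulus \(|z_1|^{b-1+o(1)}\), so it is
\(z_1^{b-1}\) times a unit. If \(b=1\) this gives \(a_1=0\), and \(f\) is a chart. If
\(b<1\) it gives \(a_1=b\), and \((z_1h_1^{1/b},h_2,\dots,h_n)\) is a chart.
\end{proof}

\subsection{Projective connections}
Fix an affine open set \(U\subset\Xo\) with \'etale coordinates \(x_1,\dots,x_n\). We shrink
it when necessary. A projective connection on \(U\) is given by symbols
\(\Gamma^k_{ij}=\Gamma^k_{ji}\) with \(\Gamma^k_{ik}=0\), and two of them differ by a
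trace-free section of \(S^2\Omega^1\otimes T\). The connection is flat if the system
\begin{equation}\label{eq:system}
   \partial_i\partial_j\psi=\Gamma^k_{ij}\partial_k\psi+P_{ij}\psi,\qquad
   P_{ij}:=\frac{\Gamma^k_{il}\Gamma^l_{jk}-\partial_k\Gamma^k_{ij}}{n-1},
\end{equation}
has \(n+1\) independent local solutions. If \(f\) is a developing map with Jacobian \(J\),
these are \(J^{-1/(n+1)}(1,f_1,\dots,f_n)\). The monodromy \(\rho\) of \eqref{eq:system}
takes values in \(SL_{n+1}(\C)\), and its projectivization is the holonomy.

For \(\nu\in\C^{n+3}\) with \(\sum\nu_k=-2\), the integrals
\(\int\prod(z-p_k)^{\nu_k}dz\) satisfy Lauricella's system. It defines a flat projective
connection \(\Gamma^L_\nu\) on \(M_{0,n+3}\) which is an affine function of \(\nu\). We
write \(A^L_\nu\), where now \(\sum\nu_k=0\), for its linear part. The holonomy around
\(p_k=p_l\) has eigenvalues proportional to \((1,\dots,1,e^{2\pi\mathrm i(\nu_k+\nu_l)})\).
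The system is irreducible if and only if no \(\nu_k\) is an integer \cite{MS}. In that case
its solutions are dual to the first cohomology of \(\PP^1\setminus\{p_k\}\) with
coefficients in a local system of rank one. If moreover \(\nu\) is real, and
\(\mu_k\in(0,1)\) is congruent to \(-\nu_k\) modulo \(\Z\), this cohomology is a polarized
variation of Hodge structure with \(h^{1,0}=\sum\mu_k-1\). When \(\sum\mu_k=2\), its period
map defines \(\omega_\mu\) \cite[\S\S2--3]{DM}.

\subsection{Variations of Hodge structure}
Let \(V\) be the dual of the local system of solutions of \eqref{eq:system}, for the
connection of a complex hyperbolic metric \(g\). It is a polarized complex variation of
Hodge structure with Hodge numbers \((1,n)\). Its Higgs bundle is \(E=\cO\oplus T\), with
the tautological Higgs field \(\theta\) and the metric \((\det g)^{-1/(n+1)}(1\oplus g)\).
Conversely, a pluriharmonic metric on \((E,\theta)\) for which the two summands are
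orthogonal induces a complex hyperbolic metric on \(T=\Hom(\cO,T)\) \cite[\S9]{Simpson}.

We use the following facts about polarized variations on the complement of a simple normal
crossing divisor in a projective manifold \(Y\), with a fixed ample class \(H\).

\begin{enumerate}
\item[(H1)] The monodromy is semisimple, and the Hodge components of a flat section are
flat. An irreducible local system underlies at most one variation, up to a shift. Local
monodromies at infinity have eigenvalues of modulus one \cite[\S1]{Deligne},
\cite{Schmid}.
\item[(H2)] Prolongation by growth gives a locally abelian parabolic Higgs bundle \(E_*\).
It has parabolic degree zero, satisfies \(\parch_2\cdot H^{n-2}=0\), and is stable if the
monodromy is irreducible. Conversely, a stable parabolic Higgs bundle with these vanishing
numbers has an adapted pluriharmonic metric, unique up to scale. Every stable one with
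\(\parc_1=0\) satisfies \(\parch_2\cdot H^{n-2}\le0\)
\cite[Chapter~5, Theorems~6.5 and~9.4]{Mochizuki}.
\item[(H3)] The Hodge filtration extends by subbundles to each Deligne extension, and the
graded bundle is the corresponding step of \(E_*\). This does not require quasi-unipotent
monodromy \cite[Theorem~A and the statement following it]{Deng}.
\item[(H4)] If the variation is real with quasi-unipotent local monodromy, its cohomology
has a functorial mixed Hodge structure. The spaces \(\Gr^p_F\) are the hypercohomology
groups of the graded pieces of the logarithmic de Rham complex of the canonical extension
\cite[\S3]{Saito}. For a variation of weight zero on a curve, with finite local monodromy,
\(H^1\) has weights one and two, and the part of weight one is the kernel of the residue map
\cite[\S13]{Zucker}.
\end{enumerate}

\begin{lemma}\label{lem:dense}
Let \(U'\) be a smooth quasi-projective variety with a complex hyperbolic metric. Then the
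holonomy is Zariski dense in \(PGL_{n+1}(\C)\), and it is infinite on every smooth
positive-dimensional subvariety.
\end{lemma}

\begin{proof}
By (H1) the algebraic monodromy group is reductive, so it is the stabilizer of its
invariant tensors. The Hodge components of these tensors are flat, hence killed by
\(\theta\) and \(\theta^*\). The Lie algebra of the group therefore contains the values of
\(\theta\) and \(\theta^*\), and these generate \(\mathfrak{sl}_{n+1}\). If the holonomy of
a subvariety were finite, the developing map would be a non-constant bounded holomorphic
map on a finite cover of it, which is impossible.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Choose a projective manifold \(Y\supset U\), with a birational morphism to \(X\), such that
\(Y\setminus U\) is a simple normal crossing divisor. We may assume that \(X'\subset Y\)
and that \(X'\setminus U\) is a smooth divisor. To the components of \(X'\setminus U\)
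outside \(D\) we assign the angle \(2\pi\).

\subsection{Existence and uniqueness}\label{ss:existence}
By (H2) and Lemma~\ref{lem:dense}, the metric \(\omega\) defines a stable parabolic Higgs
bundle \(E_*\) on \(Y\). Its determinant is trivial as a metrized bundle, so
\(\parc_1(E_*)=0\). Along each boundary component, list the distinct jumps of the filtration
in an interval of length one whose endpoints are not jumps. Let \(a\) be the vector of all
these numbers.

For \(a'\) near \(a\), keep the filtrations and replace the jumps by \(a'\). The result is
still stable, since the parabolic degree of a subsheaf is an integer plus one of finitely
many linear functions of \(a'\). The condition \(\parc_1=0\) defines a rational affine
subspace, on which \(q(a'):=\parch_2\cdot H^{n-2}\) is a quadratic polynomial with rational
coefficients. By (H2), \(q\le0\) near \(a\), and \(q(a)=0\). So the critical set \(\Pi\) of
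\(q\) is a rational affine subspace through \(a\), and \(q\) vanishes on it.

For \(a'\in\Pi\) near \(a\), (H2) gives an adapted pluriharmonic metric. It is also
pluriharmonic for \(e^{\mathrm i\vartheta}\theta\), so by uniqueness it is invariant under
\(\diag(1,e^{\mathrm i\vartheta})\). Hence \(\cO\) and \(T\) are orthogonal, and we obtain a
complex hyperbolic metric \(\omega(a')\) on \(U\).

Along \(D_i\) there are two jumps. One belongs to \(\cO\) and the tangential directions, and
the other to the normal direction. Along the other components of \(X'\setminus U\) there is
one jump. Lemma~\ref{lem:normal} shows that \(\omega(a')\) extends to \(\Xo\) and has cone
angles \(2\pi\beta_i(a')\), where \(a'\mapsto\beta(a')\) is a rational affine map. The image
of \(\Pi\) is rational and contains \(\beta\), so it contains \(\beta+W\). This proves
existence.

For uniqueness, let \(C\subset X'\) be a general complete intersection curve in \(X\). Two
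metrics with the same angles give harmonic metrics \(h,h'\) on \((E,\theta)|_{C\cap U}\)
with \(h^{-1}h'\) bounded. By \cite[Lemma~3.1]{Simpson} the function \(\tr(h^{-1}h')\) is
subharmonic, hence constant, and then \(h^{-1}h'\) is holomorphic and commutes with
\(\theta\). Being self-adjoint, it is flat. By the Lefschetz theorem and
Lemma~\ref{lem:dense} it is a scalar. So the two metrics on \(T\) agree along \(C\), and
hence everywhere.

\subsection{Rigidity}
Let \(B\subset Y\) consist of the strict transform of \(D\) and the divisors contracted in
\(X\). For \(a'\) as above, the variation \(\End_0V\) of trace-free endomorphisms is real,
has weight zero, and extends to \(Y\setminus B\). The graded pieces
\(\fg^1,\fg^0,\fg^{-1}\) of its canonical extension consist of the endomorphisms of \(E\)
that preserve all the parabolic filtrations. In particular, \emph{they do not depend on
\(a'\)}, and neither do the complexes
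\[
   \cK^p:=\bigl[\fg^p\to\fg^{p-1}\otimes\Omega^1_Y(\log B)
          \to\fg^{p-2}\otimes\Omega^2_Y(\log B)\to\cdots\bigr],
\]
whose differential is the bracket with \(\theta\). Over \(X'\) the \(\fg^p\) are the sheaves
of bounded sections. Since \(0<\beta_i<1\), they are
\[
   \fg^1=\Omega^1,\qquad
   \fg^0=\{e\in\End T: e(TD)\subset TD\},\qquad
   \fg^{-1}=T(-\log D).
\]

A class \(c\in\HH^1(Y,\cK^1)\) is represented locally on \(X'\) by a section \(\tau\) of
\(\fg^0\otimes\Omega^1(\log D)\) which is symmetric in its two covariant indices. This
section is unique up to a holomorphic tensor of pure trace type, so its trace-free part
\(\sigma(c)\) is well defined. By symmetry, \(\tau\) has no pole when one of its arguments
is tangent to \(D\). Hence its residue along \(D_i\) kills \(TD_i\), and acts on the normal
bundle by a function \(b_i(c)\). Put \(b=(b_i)\).

\begin{proposition}\label{prop:rigid}
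The map \(b\) is injective. If \(a'\) is rational, then a class in \(H^1(\Xo,\End_0V)\)
which vanishes on the meridians of all the \(D_i\) is zero.
\end{proposition}

\begin{proof}
Take \(a'\) rational, so that (H4) applies to
\(R:=H^1(Y\setminus B,\End_0V)=H^1(\Xo,\End_0V)\). Then \(\Gr^p_FR=\HH^1(Y,\cK^p)\). By the
Lefschetz theorem, \(R\) embeds in the cohomology of \(C\setminus D\), where \(C\) is a
general curve as above. So \(R\) has weights one and two, and its part \(R_1\) of weight one
is the kernel of the residue map at \(C\cap D\). We show that \(R_1=0\).

The first differential of \(\cK^2\) sends \(Q\in\Omega^1\otimes\Omega^1\), up to sign, to
\(Q_{lj}\delta^k_i-Q_{ij}\delta^k_l+(Q_{li}-Q_{il})\delta^k_j\). Taking traces shows that it
is injective for \(n\ge2\). Thus \(F^2R=0\). As \(R\) is real, its only possible Hodge types
are \((1,0)\), \((0,1)\) and \((1,1)\).

Over \(X'\), the complex \(\cK^0\) is the inclusion of \(\fg^0\) in \(\End T(-\log D)\). The
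residue identifies its cokernel with \(TD\). Hence the restriction to \(X'\) of a class
\(c\in\Gr^0_FR\) is a vector field on \(D\cap X'\), whose values on \(C\cap D\) are the
residues of \(c\). These vanish, because \(R/R_1\) has type \((1,1)\). Varying \(C\), we see
that \(c\) is zero on \(X'\). So it is zero on \(C\), and by strictness \(c=0\). Therefore
the type \((0,1)\) does not occur, and by conjugation \(R_1=0\).

This is the second assertion. By strictness the residue map is then injective on
\(\Gr^1_FR\), where it is given by the values of \(b\) on \(C\cap D\).
\end{proof}

\subsection{Linearity}
Let \((V,\nabla)\) and \((V',\nabla')\) be the variations attached to \(a\) and \(a'\).
Locally on \(Y\), choose a frame of \(E\) adapted to the grading and to the parabolic
filtrations. By (H3) it can be lifted to \(V\) and to \(V'\) without changing the Hodge level
or the growth of its members. This gives local isomorphisms \(g_\alpha:V\to V'\) which
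respect both kinds of filtration and induce the identity on \(E\).

The endomorphisms \(g_\alpha^{-1}g_{\alpha'}-1\) raise the Hodge filtration. The logarithmic
forms \(g_\alpha^{-1}\nabla'g_\alpha-\nabla\) preserve it, because the two Higgs fields
agree, and their residues along boundary components outside \(B\) are scalar. The trace-free
parts of their symbols therefore form a cocycle, with a class \(c\in\HH^1(Y,\cK^1)\). Over
\(U\) we may identify \(V\) and \(V'\) projectively by the frames \((\psi,\partial_k\psi)\).
This shows that
\[
   \sigma(c)=\Gamma(a')-\Gamma .
\]

Near \(D_i\), let \(\tau_0\) be the difference of the flat affine connections defined by the
two developing maps of Lemma~\ref{lem:normal}. It is a symmetric section of
\(\fg^0\otimes\Omega^1(\log D)\) with trace-free part \(\sigma(c)\), and its residue acts on
the normal bundle by \(\beta_i(a')-\beta_i\). A symmetric section of pure trace type has no
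pole, as one sees by inserting a vector tangent to \(D\). So \(\tau_0\) computes \(b_i(c)\),
and \(b(c)=\beta(a')-\beta\). By Proposition~\ref{prop:rigid},
\(\Gamma_t-\Gamma=\sigma(b^{-1}(t))\), which is linear in \(t\).\qed

\section{The spectral variety}\label{sec:spectral}

From now on \(r\ge1\). The symbols of \(\Gamma_t\) are meromorphic in codimension one on
\(X\), hence rational. Let \(\rho_t\) be the monodromy of \eqref{eq:system} for
\(\Gamma_t\), where \(t\in W_\C\).

\subsection{Shift operators}
Take coordinates near a component \(\{z_1=0\}\) of \(X'\setminus U\) with angle
\(2\pi b(t)\), and replace \(\psi\) by \(z_1^{(b-1)/(n+1)}\psi\). For small real \(t\),
Lemma~\ref{lem:normal} gives a fundamental matrix \(G\cdot\diag(1,\dots,1,z_1^{b-1})\) for
\((\psi,\partial_k\psi)\), with \(G\) holomorphic and invertible. The connection matrix is
polynomial in \(t\). So for all \(t\in W_\C\),
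\begin{equation}\label{eq:log}
   \text{the system has a logarithmic pole, with residue of rank}\le1
   \text{ and trace }b(t)-1 .
\end{equation}
There is no pole along the components outside \(D\).

\begin{proposition}\label{prop:periodic}
There is a lattice \(\Lambda\subset W\cap(n+1)\Z^N\) of rank \(r\) such that every trace
\(\tr\rho_t(\gamma)\) is a regular function on the algebraic torus \(W_\C/\Lambda\).
\end{proposition}

\begin{proof}
Put \(\Lambda_0:=W\cap(n+1)\Z^N\) and \(\mathbb T:=W_\C/\Lambda_0\). For small \(t\),
\eqref{eq:log} shows that the meridians of \(X'\setminus U\) act by semisimple matrices
whose eigenvalues are regular functions on \(\mathbb T\). Consider the variety of pairs
formed by a point of \(\mathbb T\) and an irreducible representation of \(\pi_1(U)\), up to
conjugacy, with the corresponding local monodromies. By Proposition~\ref{prop:rigid}, its
projection to \(\mathbb T\) is unramified at \(\rho_t\) when \(t\) is small and \(\beta+t\)
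is rational. Hence each trace is algebraic over \(\C(\mathbb T)\).

The translates of a trace by \(\Lambda_0\) are roots of one polynomial, so they are finite
in number. Finitely many traces generate all the others, so some sublattice \(\Lambda\) of
finite index preserves them all. A holomorphic function on \(W_\C/\Lambda\) which is
algebraic is regular.
\end{proof}

\begin{proposition}\label{prop:shift}
Let \(W'\subset W\) be a rational subspace and let \(m\in W'\cap\Lambda\). There is a matrix
\(S_m(x,t)\), regular on \(U\) and polynomial in \(t\in W'_\C\), which takes the solutions
\((\psi,\partial_k\psi)\) for \(\Gamma_t\) to those for \(\Gamma_{t+m}\). It is unique up to
a rational function of \(t\). It can be chosen so that \(\det S_m\) is a non-zero constant
times a product of affine functions of \(t\) with rational linear parts.
\end{proposition}

\begin{proof}
The set of \(t\) for which \(\rho_t\) is reducible is the preimage of a subvariety of the
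torus, and it does not contain \(0\). Outside it \(\rho_t\cong\rho_{t+m}\), so there is a
horizontal isomorphism, unique up to scale. In the frames used for \eqref{eq:log}, its order
along \(D_i\) is an integer which is a difference of eigenvalues of the two residues. If
\(\beta_i+t_i\notin\Z\), the order is therefore \(0\) or \(m_i\). So the isomorphism lies in
a fixed finite-dimensional space of rational matrices on \(X\). Horizontality is a linear
condition with coefficients polynomial in \(t\). This gives \(S_m\), and we remove any
common factor in \(\C[t]\) from its entries.

The determinant is independent of \(x\), because the connection matrices are trace-free.
At a general point of its zero set, \(S_m\) is neither zero nor invertible, so \(\rho_t\) is
reducible. Each component of the zero set is thus an algebraic hypersurface whose image in
the torus is not Zariski dense. By Ax's theorem \cite{Ax}, such a hypersurface is a translate
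of a rational hyperplane.
\end{proof}

\begin{lemma}\label{lem:constant}
Let \(0\ne m\in\Lambda\), let \(U'\to U\) be an \'etale morphism from a connected variety,
and let \(N\) be a normal subgroup of \(\pi_1(U')\). If \(\tr\rho_{sm}(\gamma)\) is
independent of \(s\in\C\) for all \(\gamma\in N\), then the holonomy of \(\omega\) is
trivial on \(N\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dense}, \(\rho_0(N)\) is central or Zariski dense. In the second case
\(\rho_{sm}|_N\cong\rho_0|_N\) is irreducible. The projective image of any element of
\(\pi_1(U')\) is then determined by its action on \(N\), so the projectivization of
\(\rho_{sm}\) is independent of \(s\) on \(\pi_1(U')\). But the image of this group contains a
power of each meridian, and some angle varies with \(s\).
\end{proof}

\subsection{The semiclassical limit}
Replace \(t\) by \(t/\hbar\) and put \(\Psi:=(\psi,\hbar\partial_k\psi)\). Then
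\eqref{eq:system} becomes
\begin{equation}\label{eq:hbar}
   d\Psi=\bigl(\hbar^{-1}\bA(t)+\bB(t)+\hbar\bC\bigr)\Psi .
\end{equation}
By flatness, the components of \(\bA\) commute. They are the transposed multiplication
matrices of an algebra \(\cR\), which is free over \(\cO(U)[t]\) with basis
\(1,y_1,\dots,y_n\), and has the relations
\begin{equation}\label{eq:algebra}
   y_iy_j=(A_t)^k_{ij}\,y_k+\tfrac1{n-1}(A_t)^k_{il}(A_t)^l_{jk}.
\end{equation}
We regard a point of its spectrum as a covector \(y=\sum y_k\,dx_k\). The \(n+1\) points over
\((x,t)\), counted with multiplicity, have sum zero. We call them the \emph{sheets}. If they
are distinct, then they are affinely independent and they determine \(A_t\).

We first restrict to a line \(t=sm\), with \(0\ne m\in\Lambda\). In the frame
\((\psi,s^{-1}\partial_k\psi)\) the connection matrix is \(\Theta(s)=s\bA(m)+O(1)\). We write
\(S(s)\) for the shift operator from \(s\) to \(s+1\) in these frames.

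\begin{proposition}\label{prop:reduced}
For every non-zero \(m\in\Lambda\), the sheets \(y^0,\dots,y^n\) over \((x,m)\) are distinct
for general \(x\). After division by a power of \(s\), we have
\(S(s)=S_\infty+O(s^{-1})\). The eigenvalues \(w_i\) of \(S_\infty\) are non-zero, their
product is constant, and \(d\log w_i=y^i\).
\end{proposition}

\begin{proof}
\emph{Formal splitting.}
Let \(y^\alpha\) be the distinct sheets, with multiplicities \(d_\alpha\), defined over a
finite extension \(L\) of \(\C(X)\). Choose a constant vector field \(\partial\) separating
them. The splitting lemma \cite{Wasow} gives a gauge transformation over \(L[[s^{-1}]]\)
which makes \(\Theta(\partial)\) block diagonal, with one block for each \(\alpha\). If
\(\Theta'\) and \(\Theta''\) have leading terms without a common eigenvalue, the equation
\(\partial Z=\Theta'Z-Z\Theta''\) has no non-zero solution over \(L((s^{-1}))\). So by
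flatness all of \(\Theta\) is block diagonal, and so is \(S\). On each block,
\[
   d\log\det S_\alpha=\tr\Theta_\alpha(s+1)-\tr\Theta_\alpha(s)
   =d_\alpha y^\alpha+O(s^{-1}).
\]
Thus \(d_\alpha y^\alpha=d\log f_\alpha\), where \(f_\alpha\in L^*\) is the leading
coefficient of \(\det S_\alpha\).

\emph{Distinct sheets.}
The product of the \(f_\alpha\) is constant. Suppose that there are at most \(n\) of them.
Then there are an \'etale morphism \(U'\to U\) and a topologically locally trivial algebraic
fibration of \(U'\), with connected fibres of positive dimension, on whose fibres all the
\(f_\alpha\) are constant. Along a loop \(\gamma\) in a fibre, \(\bA(m)\) is nilpotent. Given
\(\varepsilon>0\), we can divide \(\gamma\) into finitely many arcs, on each of which some
fixed norm makes \(\|\bA(m)\|\le\varepsilon\). Hence
\(\tr\rho_{sm}(\gamma)=O(e^{\varepsilon|s|})\). This trace is a Laurent polynomial in
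\(e^{2\pi\mathrm is}\), so it is constant. By Lemma~\ref{lem:constant} the fibres have
trivial holonomy, contrary to Lemma~\ref{lem:dense}.

\emph{Equal orders.}
Fix a general point \(x\). Truncating the formal gauge transformation at high order, we may
assume that \(S(s)=\diag(s^{k_i}f_i)(1+O(s^{-1}))\). It remains to show that the integers
\(k_i\) are equal. Fix a large integer \(s_0\) and put \(Z_j:=S(s_0+j-1)\cdots S(s_0)\). For
each loop \(\gamma\),
\[
   Z_j\,\rho_{s_0m}(\gamma)\,Z_j^{-1}=\rho_{(s_0+j)m}(\gamma)=O(e^{Cj}).
\]
The matrices \(\rho_{s_0m}(\gamma)\) span the matrix algebra, so
\(\|Z_j\|\,\|Z_j^{-1}\|=O(e^{Cj})\). Hence \(\|Z_j\|\le C^j(j!)^{\bar k}\), where \(\bar k\)
is the mean of the \(k_i\). Suppose that \(k:=\max k_i>\bar k\). Write \(v=(v',v'')\), where
\(v'\) collects the coordinates with \(k_i=k\). For large \(s\), the matrix \(S(s)\)
preserves the cone \(\|v''\|\le\|v'\|\), and it expands the vectors of this cone by at least
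\(cs^k\). So \(\|Z_j\|\ge c^j(j!)^k\), a contradiction.
\end{proof}

Let \(K\) be an algebraic closure of \(\C(X)\). The \emph{spectral variety} is
\[
   \Sigma:=\operatorname{Proj}(\cR\otimes K)\subset\PP_K^{r+n-1},
\]
with homogeneous coordinates \((t,y)\). It is finite and flat of degree \(n+1\) over
\(\PP(W_K)\). So it is Cohen--Macaulay, and by Proposition~\ref{prop:reduced} it is reduced.
That proposition also shows that
\begin{equation}\label{eq:rational}
   \text{the fibre of \(\Sigma\) over \emph{every} rational point of \(\PP(W)\) has
   \(n+1\) distinct points.}
\end{equation}
From now on \(t_1,\dots,t_r\) are the coordinates on \(W\) given by a basis of
\((n+1)\Lambda\). For \(\varphi=(\varphi_a)\) and \(t\in\Z^r\) we write
\(\varphi^t:=\prod\varphi_a^{t_a}\).

\begin{proposition}\label{prop:phi}
There are rational functions \(\varphi_1,\dots,\varphi_r\) on \(\Sigma\), regular and
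invertible outside the preimage of finitely many rational hyperplanes of \(\PP(W)\), such
that
\begin{equation}\label{eq:legendre}
   d_x\log\varphi_a=\frac{\partial y}{\partial t_a},\qquad
   \sum_at_a\,d\log\varphi_a=y .
\end{equation}
Here \(d_x\) is taken with \(t\) fixed, and \(d\) is the total differential in \((x,t)\).
For \(t\in\Z^r\) outside a proper subvariety, the \(n+1\) values of \(\varphi^t\) over \(t\)
are proportional to the eigenvalues \(w_i\) attached to the direction \(m=t\).
\end{proposition}

\begin{proof}
Take \(W'=W\) in Proposition~\ref{prop:shift}. As above, \eqref{eq:hbar} and the \(S_m\) can
be diagonalized simultaneously as formal series in \(\hbar\), with coefficients algebraic in
\((x,t)\). The shift acts by \(t\mapsto t+\hbar m\). Let \(\hbar^{-k_{i,m}}\phi_{i,m}\) be
the leading term of the \(i\)-th entry of \(S_m\). Horizontality gives
\(d_x\log\phi_{i,m}=\partial_my^i\).

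The shift operator on a general rational line is, up to a scalar, a product of the operators
attached to a basis of \(\Lambda\) and of their inverses. Leading terms multiply, so
Proposition~\ref{prop:reduced} shows that \(k_{i,m}\) is independent of \(i\). The leading
coefficient of \(S_m\) is therefore invertible. It commutes with \(\bA\), so it is
multiplication by a homogeneous element \(\phi_m\in\cR\). The norm \(\Nm\phi_m\) is the
leading part of \(\det S_m\), which is a constant times a product of rational linear forms.
Let \(m_1,\dots,m_r\) be the basis of \(\Lambda\) that gives our coordinates, and put
\[
   \varphi_a:=\phi_{m_a}^{\,n+1}/\Nm\phi_{m_a}.
\]
This gives all the assertions except the second identity.

By uniqueness, \(S_m(t+m')S_{m'}(t)\) and \(S_{m'}(t+m)S_m(t)\) are proportional. At first
order in \(\hbar\), this says that \(\partial_{m'}\log\phi_{i,m}-\partial_m\log\phi_{i,m'}\)
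is independent of \(i\). Since \(\varphi_a\) has norm one, it follows that
\(\partial_b\log\varphi_a=\partial_a\log\varphi_b\). The \(\varphi_b\) have degree zero, so
\(\sum_at_a\partial_b\log\varphi_a=0\). Finally \(y\) has degree one, so
\(\sum_at_a\partial_ay=y\).
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

Let \(0\ne m\in\Lambda\), and use the notation of Proposition~\ref{prop:reduced}. Shrink
\(U\) so that the \(w_i\) are distinct at every point. Write
\(S(s)=S_\infty+S_1s^{-1}+\dots+S_ds^{-d}\), with \(d\ge1\).

\emph{The local system.}
Let \(\mathcal M\) be the free module over \(\cO(U)\otimes\C(s)\) on the symbols
\(\Psi=(\psi,s^{-1}\partial_k\psi)\). The derivations \(\partial_k\) act on it by
\eqref{eq:system}. They commute with the bijection \(\tau\) defined by
\(\tau(g(s)\Psi)=g(s+1)S(s)\Psi\). Letting \(z\) act by \(\tau\), and \(z\partial_z\) by
\(-s\), makes \(\mathcal M\) a \(\mathcal D\)-module on \(U\times\C^*\). Let \(\mathcal N\) be
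the submodule generated by \(\psi\). It lies in the span of the \(s^j\Psi\), \(j\ge0\), over
\(\cO(U)[z^{\pm1}]\).

The definition of \(\tau\) gives
\[
   z(s-1)^d\Psi=\bigl(S_\infty s^d+S_1s^{d-1}+\dots+S_d\bigr)\Psi .
\]
This is a differential equation in \(z\) with leading coefficient \(z-S_\infty\). As a
first-order system for \((s^j\Psi)_{j<d}\), it has only simple poles, at \(0\), \(\infty\) and
the \(w_i\), and the residue at \(w_i\) has rank at most one. So \(\mathcal N\) is a flat
vector bundle where \(\det(z-S_\infty)\ne0\). We take for \(\LL\) its local system of
solutions, and we identify a solution with its value \(f\) on \(\psi\). For general \(x\),
the restriction \(\LL_x\) is a subquotient of the solutions of the first-order system. This
proves (i).

\emph{The integrals.}
Each \(f\) satisfies \eqref{eq:system} with \(s\) replaced by \(-z\partial_z\). Integration by
parts shows that \(\int z^{s-1}f\,dz\) solves \eqref{eq:system} for \(\Gamma_{sm}\). This
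defines a morphism of local systems on \(U\), from
\(H_1(\C^*\setminus w(x),\LL_x\otimes z^s)\) to the solutions. The target is irreducible for
all but countably many \(s\). So to prove (ii), it suffices to derive a contradiction from
the vanishing of this morphism for uncountably many \(s\).

Let \(\gamma\) be a piecewise smooth Jordan curve through \(0\), radial near \(0\), which
encloses \(w_i\) and no other point of \(w(x)\). Continue any branch \(f\) along \(\gamma\).
For \(s\) outside a countable set, \(\gamma\) can be closed up near \(0\) to a twisted cycle.
The period is meromorphic in \(s\), and equals \(\int_\gamma z^{s-1}f\,dz\) when
\(\operatorname{Re}s\) is large. Under our assumption this integral vanishes for all large
integers \(s\). By the moment criterion for boundary values, \(z^jf\) extends holomorphically
to the interior of \(\gamma\) for large \(j\).

So all branches are holomorphic at all the \(w_i\), and they are finite sums of terms
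\(c(x)z^a(\log z)^j\). A non-zero polynomial \(q(-z\partial_z)\) kills them all. It follows
that a power of \(\det(z-S_\infty)\) kills the non-zero element \(q(s)\psi\) of
\(\mathcal M\). Hence there is a non-zero \(e\in K(s)^{n+1}\) with \(\tau e=w_ie\) for some
\(i\). In the formal diagonal frame, comparison of leading terms shows that \(e\) lies on the
\(i\)-th axis. The line \(K(s)e\) is therefore preserved by the \(\partial_k\). So
\(\rho_{sm}\) is reducible on a subgroup of finite index, for all but finitely many \(s\).
For integer \(s\) we have \(\rho_{sm}\cong\rho_0\), and this contradicts
Lemma~\ref{lem:dense}.

\emph{The holonomy.}
Let \(\gamma\) be a loop in \(U\) whose image in \(\Conf\) is contractible. Over \(\gamma\),
the bundle with fibres \(\C^*\setminus w(x)\) is trivial, compatibly with \(\log z\).
Continuation along \(\gamma\) is then an automorphism of \(\LL_x\), independent of \(s\), and
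it induces the monodromy on twisted homology. By (ii), the eigenvalues of
\(\rho_{sm}(\gamma)\) lie in a fixed finite set for all but countably many \(s\). So the trace
is constant, and Lemma~\ref{lem:constant} gives (iii).\qed

\section{Proof of Theorem C}\label{sec:C}

Assume that \(r\ge4\). The variety \(\Sigma\) spans \(\PP^{r+n-1}\), and it has codimension
\(n\) and degree \(n+1\). Being arithmetically Cohen--Macaulay, it is connected in codimension
one \cite{Hartshorne}. We use two classical theorems about such varieties.

\begin{itemize}
\item (Xamb\'o \cite{Xambo}.) Each irreducible component has minimal degree in its span. The
components can be ordered so that each one after the first meets the union of its
predecessors in a linear space of dimension \(r-2\).
\item (Del Pezzo--Bertini \cite{EH}.) An irreducible variety of minimal degree is normal. It
is a linear space, a smooth quadric, the Veronese surface, a smooth rational normal scroll,
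or a cone over one of these.
\end{itemize}

\subsection{The components}\label{ss:components}
Let \(\Sigma_\alpha\) be a component, of degree \(\delta=\delta_\alpha\). For a prime divisor
\(F\subset\Sigma_\alpha\), put \(v_F:=(\operatorname{ord}_F\varphi_a)\in\Z^r\) and
\(\ell_F(t):=t\cdot v_F\). With \(x\) fixed, \eqref{eq:legendre} reads
\(\sum t_a\,d\log\varphi_a=0\). Taking the residue along \(F\) gives
\begin{equation}\label{eq:residue}
   F\subset\{\ell_F=0\}.
\end{equation}

\begin{lemma}\label{lem:scroll}
Suppose that \(\delta\ge2\).
\begin{enumerate}
\item[(i)] There is no non-zero \(u\in\Z^r\) for which \(\varphi^u\) is, on
\(\Sigma_\alpha\), the product of an element of \(K\) and an element of \(\C(t)\).
\item[(ii)] The component \(\Sigma_\alpha\) is a smooth scroll.
\end{enumerate}
\end{lemma}

\begin{proof}
For \(u\) as in (i), \eqref{eq:legendre} shows that \(\partial_uy\) is independent of \(t\)
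and of the sheet. So the affine cone over \(\Sigma_\alpha\) is invariant under translation by
\((u,\partial_uy)\). Its fibre over \(t=0\) is a single point, hence so is its fibre over
\(u\). This contradicts \eqref{eq:rational}.

Consider the forms \(\ell_F\ne0\) whose zero set on \(\Sigma_\alpha\) is reducible. Suppose
that they had a common non-zero root, which we may take to be some \(u\in\Z^r\). By
\eqref{eq:residue}, the divisor of \(\varphi^u\) would be a rational combination of whole
hyperplane sections \(\{\ell_F=0\}\), and a multiple of \(u\) would violate (i). So these forms
span \(W^*\), and they have no common zero on \(\Sigma_\alpha\).

Every reducible hyperplane section of a cone contains its vertex, so \(\Sigma_\alpha\) is not
a cone. A smooth quadric of dimension \(r-1\ge3\) has no reducible hyperplane section, and the
Veronese surface has the wrong dimension. This proves (ii).
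\end{proof}

For \(v\in\Z^r\) and a scalar \(c\), write \(c^v:=(c^{v_1},\dots,c^{v_r})\). A \emph{Horn
monomial} is a map \(h(t)=\prod_j(t\cdot v_j)^{v_j}\) with \(\sum v_j=0\). It satisfies
\(\sum t_a\,d\log h_a=0\). On a linear component, \eqref{eq:residue} and
\eqref{eq:legendre} give
\begin{equation}\label{eq:linear}
   \varphi=h_\alpha(t)\,c_\alpha,\qquad y=t\cdot d\log c_\alpha,
\end{equation}
where \(h_\alpha\) is a Horn monomial and \(c_\alpha\in(K^*)^r\).

Now let \(\Sigma_\alpha\) be a scroll, with projection \(z:\Sigma_\alpha\to\PP^1\) written in a
general coordinate. Each hyperplane section has exactly one component that dominates
\(\PP^1\), and that component has multiplicity one. Let \(h_\alpha:=\prod\ell_F^{v_F}\), where
\(F\) runs over the dominant components of the divisors of the \(\varphi_a\). Taking degrees on
a fibre shows that \(h_\alpha\) is a Horn monomial. The quotient \(\varphi/h_\alpha\) is
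constant on the fibres, so
\[
   \varphi=h_\alpha(t)\,g_\alpha(z),\qquad
   g_\alpha(z)=c_\alpha\prod_{k=1}^{\kappa}(z-p_k)^{v_k}.
\]
Here the \emph{punctures} \(p_k\in K\) are distinct, the \(v_k\in\Z^r\) are non-zero, and
\(\sum v_k=0\). By Lemma~\ref{lem:scroll}(i), the \(v_k\) span \(\Q^r\). Put
\(\ell_k(t):=t\cdot v_k\). Then \eqref{eq:legendre} says that, on \(\Sigma_\alpha\),
\begin{equation}\label{eq:master}
   \eta_t(z):=\sum_k\frac{\ell_k(t)}{z-p_k}=0,\qquad
   y=t\cdot d\log c_\alpha+\sum_k\frac{\ell_k(t)\,dp_k}{p_k-z}.
\end{equation}
A general fibre of the scroll maps isomorphically to the hyperplane \(\{t:\eta_t(z)=0\}\).
Hence \(\delta=\kappa-2-e\), where \(e\) is the degree of the divisor \(Z\) of common zeros of
the forms \(\eta_t\,dz\).

For a rational function \(u(z)=O(z^{-4})\) whose only poles are simple poles at the \(p_k\),
put \(\langle u\rangle:=\sum_k(\Res_{p_k}u)\,dp_k\). This is a one-form in \(x\).

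\begin{lemma}\label{lem:basepoint}
We have \(Z=0\), so that \(\kappa=\delta+2\). The map \(u\mapsto\langle u\rangle\) is
injective.
\end{lemma}

\begin{proof}
The functions \(u\) that vanish on \(Z\) form a space of dimension
\(\kappa-3-e=\delta-1\). If \(z'\) and \(z''\) are two moving zeros of \(\eta_t\), then
\eqref{eq:master} gives
\[
   y(z')-y(z'')=(z'-z'')\,\Bigl\langle\frac{\eta_t}{(z-z')(z-z'')}\Bigr\rangle .
\]
The sheets are affinely independent, so these differences span a space of dimension
\(\delta-1\). Thus \(\langle\cdot\rangle\) is injective on the functions that vanish on \(Z\).

Suppose that \(z_0\) has multiplicity \(e_0\ge1\) in \(Z\). Since \(r\ge3\), there is a non-zero
\(t\in W_K\) for which \(\eta_t\) vanishes at \(z_0\) to order at least \(e_0+2\). Differentiate
the identity \(\sum v_k/(z_0-p_k)=0\) with respect to \(x\), and pair the result with \(t\). As
\(\eta_t'(z_0)=0\), we get \(\langle\eta_t/(z-z_0)^2\rangle=0\). But \(\eta_t/(z-z_0)^2\) is
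non-zero and vanishes on \(Z\), a contradiction.
\end{proof}

\subsection{How the components meet}
Using Xamb\'o's ordering, join each component after the first to one earlier component which it
meets in a linear space of dimension \(r-2\). This makes the components the vertices of a tree.

\begin{lemma}\label{lem:join}
All the \(h_\alpha\) agree up to constant factors, which we absorb in the \(c_\alpha\). Every edge
joins a scroll \(\Sigma_\alpha\) to a linear component \(\Sigma_{\alpha'}\), and
\(c_{\alpha'}=g_\alpha(q)\) for a point \(q\in\PP^1(K)\) which is not a puncture.
\end{lemma}

\begin{proof}
Let \(J\subset\Sigma_\alpha\cap\Sigma_{\alpha'}\) be the linear space of an edge. It projects onto
a hyperplane \(L\subset W_K\). By \eqref{eq:rational}, \(L\) contains no non-zero rational vector.
In particular \(\varphi\) is regular and invertible at the general point of \(J\). Since
\(\dim J\ge2\), the space \(J\) is a fibre of any scroll that contains it. It is not the fibre over
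a puncture \(p_k\), which projects to the rational hyperplane \(\ell_k=0\).

Comparing the two expressions for \(\varphi\) on \(J\), we see that \(h_\alpha/h_{\alpha'}\) is
constant on \(L\). This quotient is a constant times a product of powers of pairwise
non-proportional rational linear forms. Their restrictions to \(L\) are still pairwise
non-proportional, for otherwise \(L\) would contain a rational subspace of dimension \(r-2\). So the
quotient is constant, and the remaining factors of \(\varphi\) agree on \(J\).

If both components were linear, then \(c_\alpha=c_{\alpha'}\), and they would coincide by
\eqref{eq:linear}. Suppose that both are scrolls, and that \(J\) is the fibre over \(q\) in the first
and over \(q'\) in the second. Then \(g_\alpha(q)=g_{\alpha'}(q')\). By \eqref{eq:legendre}, all
differences between sheets of the two components are pulled back from
\(M_{0,\kappa+1}\times M_{0,\kappa'+1}\), the moduli space of the punctures together with \(q\) and
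\(q'\). This space has dimension \(\delta+\delta'\), and the differences span \(\delta+\delta'-1\)
dimensions. So, as \(x\) varies, the configurations fill a subvariety of codimension at most one.

On the other hand, the vectors \(\sum v_k/(q-p_k)\) and \(\sum v'_k/(q'-p'_k)\) are proportional, as
both define \(L\). They are non-zero by Lemma~\ref{lem:basepoint}. The derivatives of the first one
with respect to the \(p_k\) span \(\C^r\). So proportionality is a condition of codimension
\(r-1\ge2\), a contradiction.
\end{proof}

We call \(q\) a \emph{marked point} of the scroll. Different edges at a scroll give different marked
points, by \eqref{eq:linear}. For each scroll, let \(M_\alpha\) be the moduli space of its punctures
and marked points, and put \(M:=\prod M_\alpha\). Counting the edges of the tree and using
Lemma~\ref{lem:basepoint}, we get
\[
   \dim M=\sum_{\text{scrolls}}(\delta_\alpha-1)+\#\{\text{edges}\}
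         =\sum_{\text{components}}\delta_\alpha-1=n .
\]
The ratios of the values of \(\varphi\) on two sheets are algebraic functions of \(t\) and of the point
of \(M\). So all differences of sheets are pulled back from \(M\). They span \(n\) dimensions, and
therefore a finite cover of \(X\) maps dominantly to \(M\).

\begin{lemma}\label{lem:one}
There is exactly one scroll.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:join} there is at least one. If there are more, then some linear component
\(\Sigma_o\) has at least two neighbours. Let \(\Sigma_\alpha\) be one of them. Write
\(M=M'\times M''\), where \(M'\) comes from the branch of the tree at \(\Sigma_o\) that contains
\(\Sigma_\alpha\), and \(M''\) from the other branches. Both factors have positive dimension.

Choose a Zariski open set \(M^\circ\subset M\) and a connected finite \'etale cover
\(U'\to M^\circ\) with an \'etale morphism to \(U\). After shrinking \(M'\) and \(M''\), each
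divisorial component \(F\) of \((M'\times M'')\setminus M^\circ\) dominates both factors. For
\(t\in\Z^r\), let \(\tilde w_i\) be the values of \(\varphi^t\) on the sheets over \(t\), divided by
its value on \(\Sigma_o\). Then \(d\log\tilde w_i=y^i-y^o\).

\emph{For general \(t\), the \(\tilde w_i\) are distinct at the general point of each \(F\).}
Fix a general point of \(F\), with conormal vector \((\xi',\xi'')\). Both components of this vector
are non-zero. If \(\tilde w_i=\tilde w_j\) along \(F\), then \(y^i-y^j\) is a multiple of
\((\xi',\xi'')\). Two sheets on the same side, where \(\Sigma_o\) counts for both sides, differ by a
non-zero covector from one factor. So one of our sheets, say the \(i\)-th, lies in the branch of
\(\Sigma_\alpha\), and \(y^i-y^o\) is a multiple of \(\xi'\).

Let \(q\) be the marked point of \(\Sigma_o\) on \(\Sigma_\alpha\). On \(M_\alpha\), the form
\(y^i-y^o\) restricts to \(t\cdot d\log(g_\alpha(z)/g_\alpha(q))\), where \(z\ne q\) is a zero of
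\(\eta_t\) or another marked point. The coefficient of \(dp_k\) in this form is
\(\ell_k(t)(z-q)/((p_k-z)(p_k-q))\). Hence \((\ell_k(t))_k\) lies in the span of the two fixed vectors
\((\xi'_k(p_k-q))_k\) and \((\xi'_k(p_k-q)p_k)_k\). As \(r>2\), this fails for general \(t\).

\emph{The holonomy factors through the product.}
Fix such a \(t\), general also in the sense of Proposition~\ref{prop:phi}. The \(\tilde w_i\) define a
morphism to \(\Conf\) on an open set \(M_t\subset M'\times M''\) that meets every \(F\). The kernel \(N\)
of \(\pi_1(M^\circ)\to\pi_1(M'\times M'')\) is normally generated by the meridians of the \(F\). So
each element of \(N\cap\pi_1(U')\) is represented by a loop in \(M^\circ\cap M_t\) whose image under
\(\tilde w\) is contractible.

The configurations \(w\) and \(\tilde w\) differ by a common factor. So the image of this loop under
\(w\) is homotopic to a multiple of the loop that rotates \(\C^*\). Since \(\prod w_i\) is constant,
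that multiple is zero. By Theorem~B(iii), the holonomy of \(U'\) factors through its image in
\(\pi_1(M')\times\pi_1(M'')\), which has finite index.

This image contains a product \(G'\times G''\) of subgroups of finite index. The holonomy groups of
\(G'\) and \(G''\) commute, and together they generate a Zariski dense subgroup of the simple group
\(PGL_{n+1}(\C)\). So one of them is trivial. The general fibres of \(U'\) over the other factor then
have finite holonomy, contrary to Lemma~\ref{lem:dense}.
\end{proof}

\subsection{Identification of the connection}
By Lemma~\ref{lem:one}, \(M=M_{0,n+3}\). List the punctures and the marked points as
\(p_1,\dots,p_{n+3}\), and put \(\ell_k=0\) for the marked points. Then \(\ell=(\ell_k)\) embeds \(W\)
in \(\{\sum\nu_k=0\}\), so \(r\le n+2\). We fix the last three points at finite constant values, and
use \(p_1,\dots,p_n\) as coordinates.

The sheets of \(A^L_\nu\) are the differentials of the critical values of
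\(\sum\nu_k\log(z-p_k)\), minus their mean. This is seen from Lauricella's equations, or by the saddle
point method. To describe them algebraically, put
\[
   \mathcal H:=\Bigl\{u\in K^{n+3}:\sum u_k=\sum p_ku_k=0\Bigr\}.
\]
The functions \(\nu_k=p_ku_k-u_k'\) and \(y=\sum u_k\,dp_k\) identify
\(\mathcal H\oplus\mathcal H\ni(u,u')\) with the space of pairs \((\nu,y)\). The locus \(u'=zu\) is
given by \(u_k=\nu_k/(p_k-z)\), with \(z\) a critical point. So, after subtracting the mean from
\(y\), the spectral variety of \(A^L\) is the Segre variety
\[
   \Sigma^L=\PP^1\times\PP^n\subset\PP^{2n+1}.
\]
Comparing with \eqref{eq:master} and Lemma~\ref{lem:join}, we get \(A_t=A^L_{\ell(t)}\). Thus
\(\Sigma\) is the proper intersection of \(\Sigma^L\) with \(n+2-r\) hyperplanes.

\begin{proposition}\label{prop:lauricella}
There is a constant \(\nu\in\C^{n+3}\), with \(\sum\nu_k=-2\), such that \(\Gamma=\Gamma^L_\nu\).
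\end{proposition}

\begin{proof}
Fix \(\nu^0\) with sum \(-2\), and put \(\Delta:=\Gamma-\Gamma^L_{\nu^0}\). The two flat families
\(\Gamma+A_t\) and \(\Gamma^L_{\nu^0}+A_t\) have the same matrix \(\bA\) in \eqref{eq:hbar}. Their
matrices \(\bB\) differ by \(\dot\bA\), the derivative of \(\bA\) when \(A_t\) is moved in the
direction \(\Delta\).

\emph{The tensor \(\Delta\) is pointwise of Lauricella type.}
Subtracting the terms of order \(\hbar^{-1}\) in the two flatness equations gives
\(\bA\wedge\dot\bA+\dot\bA\wedge\bA=0\). So replacing \(A_t\) by \(A_t+\varepsilon\Delta\) in
\eqref{eq:algebra} defines a flat first-order deformation of the cone over \(\Sigma\), of degree
\(-1\). It is determined by a section of \(N_\Sigma(-1)\), where \(N_\Sigma=N_{\Sigma^L}|_\Sigma\) is
the normal bundle.

We have \(N_{\Sigma^L}(-1)=\cO(1)\boxtimes\mathcal Q\), where \(\mathcal Q=T_{\PP^n}(-1)\). Its
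sections are the constant vector fields on \(K^{2n+2}\). By the Euler sequence,
\(\mathcal Q(-j)\) has no cohomology for \(1\le j\le n-1\). Since \(n+2-r\le n-1\), the Koszul complex
shows that every section over \(\Sigma\) extends to \(\Sigma^L\). The deformation is therefore obtained
by translating the cone over \(\Sigma^L\). The translation has no \(y\)-component, because the sheets
keep sum zero. Hence \(\Delta=A^L_\lambda\) for some \(\lambda\in K^{n+3}\) with \(\sum\lambda_k=0\).

\emph{The vector \(\lambda\) is constant.}
Diagonalize both systems formally, with the same leading gauge transformation. The diagonal entries
are closed one-forms in \(x\). Their terms of order \(\hbar^0\) differ by the diagonal entries of
\(\dot\bA\), which are the first variations \(\dot y^i\) of the sheets. So each \(\dot y^i\) is closed.

For the sheet given by a zero \(z_i(x,t)\) of \(\eta_t\), we have
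\(\dot y^i=\sum_k\lambda_k\,d_x\log(z_i-p_k)\), up to a term independent of \(i\). Indeed, for constant
\(\lambda\) this is the differential of the variation of the critical value, and both sides are
pointwise linear in \(\lambda\). Hence the two-form
\begin{equation}\label{eq:twoform}
   \sum_k\frac{d\lambda_k\wedge(d_xz_i-dp_k)}{z_i-p_k},
   \qquad\text{where}\quad
   d_xz_i=-\frac1{\eta_t'(z_i)}\sum_k\frac{\ell_k(t)\,dp_k}{(z_i-p_k)^2},
\end{equation}
is independent of \(i\).

Fix general \(x\) and \(z_0\). The \(t\in W_\C\) with \(\eta_t(z_0)=\eta_t'(z_0)=0\) form a space of
dimension \(r-2\), and for its general member \(z_0\) is exactly a double zero. As we approach such a
\(t\), two zeros \(z_\pm\) tend to \(z_0\), and \(\eta'_t(z_+)\sim-\eta'_t(z_-)\to0\). Equality of the
two forms \eqref{eq:twoform} forces
\[
   \Bigl(\sum_k\frac{d\lambda_k}{z_0-p_k}\Bigr)\wedge
   \Bigl\langle\frac{\eta_t}{(z-z_0)^2}\Bigr\rangle=0 .
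\]
By Lemma~\ref{lem:basepoint}, the second factor ranges over a space of dimension \(r-2\ge2\). So the
first factor vanishes for general \(z_0\), and all the \(d\lambda_k\) are zero. Take
\(\nu=\nu^0+\lambda\).
\end{proof}

\begin{proof}[Proof of Theorem~C]
By Lemma~\ref{lem:dense}, Lauricella's system with exponents \(\nu\) is irreducible, so no \(\nu_k\)
is an integer. By (H1) all the sums \(\nu_k+\nu_l\) are real, and so \(\nu\) is real. Let
\(\mu_k\in(0,1)\) be congruent to \(-\nu_k\). On a finite cover of an open subset of \(X\), the
variation of \(\omega\) and the Deligne--Mostow variation have the same irreducible local system, up
to a unitary character. By (H1) their Hodge filtrations agree. Hence \(\sum\mu_k-1=1\), and \(\omega\)
is the pull-back of \(\omega_\mu\).

The ruling of the scroll, its punctures and its marked points are determined by \((\Sigma,\varphi)\),
which is defined over \(\C(X)\). The vector \(\nu\) is determined by \(\Gamma^L_\nu\). So the Galois
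group of \(K/\C(X)\) acts on our point of \(M_{0,n+3}(K)\) through permutations that preserve \(\nu\),
and hence \(\mu\). The map therefore descends to \(f:X\dashrightarrow M_{0,n+3}/G_\mu\).
\end{proof}

\section{Proof of Theorem D}\label{sec:D}

\subsection{The metrics}
Let \(X\) be the GIT quotient of the space of conics \(Q=\sum q_{ij}u_iu_j\) by the diagonal torus of
\(SL_3\). A conic with at most one vanishing coefficient is stable, and has trivial stabilizer in the
diagonal torus of \(PGL_3\). Such conics cover \(X\) outside codimension two. Let \(D\) be the divisor
of the seven principal minors of \((q_{ij})\). Take \(a\in\R^3\) near
\((\frac12,\frac12,\frac12)\), put \(s:=(a_1+a_2+a_3)/2\), and consider the multivalued form
\[
   \zeta:=u_1^{a_1}u_2^{a_2}u_3^{a_3}\,Q^{-s}\,
   d\log\frac{u_1}{u_3}\wedge d\log\frac{u_2}{u_3}.
\]

Since no \(a_i\) is an integer, the periods of \(\zeta\) are all the solutions of a non-resonant
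\(A\)-hypergeometric system of rank four \cite{GKZ}. This system consists of the quadrics of the
Veronese surface, in the operators \(\partial/\partial q_{ij}\), and of three Euler equations with
eigenvalues \(-a_i\). On the Veronese cone, the symbols of the Euler operators are \(u_i(Qu)_i\). They
have no non-trivial common zero when the principal minors are non-zero. The quotient of the Veronese
ring by them then has Hilbert function \((1,3)\). So on \(\Xo\) the system is equivalent to one of the
form \eqref{eq:system}, with \(\Gamma\) affine in \(a\). The spectral variety of this three-parameter
family is the Veronese surface.

The complement of the conic and the coordinate triangle has Euler number four. Its cohomology with
coefficients in the unitary local system of \(\zeta\) is concentrated in degree two, and it is a pure
polarized Hodge structure \cite{Timmerscheidt}. The square-integrable holomorphic two-forms are the
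constant multiples of \(\zeta\). For the dual local system they would be multiples of
\(\prod u_i^{1-a_i}Q^{s-1}\) by a polynomial of degree \(-1\), so there are none. The Hodge numbers are
therefore \((1,3,0)\), and the periods of \(\zeta\) define a complex hyperbolic metric on \(\Xo\).

At a general point of each component of \(D\) there is a single simple pinch. So there is a basis of
periods \(\psi_0,\psi_1,\psi_2,z_1^b\psi_3\), with the \(\psi_j\) holomorphic \cite{Pham}. Scaling the
vanishing cycle gives, for \(\{i,j,k\}=\{1,2,3\}\),
\[
   b=1-s\ \text{ on }\det q=0,\qquad
   b=a_k-s+\tfrac12\ \text{ on }q_{ii}q_{jj}=q_{ij}^2,\qquad
   b=s-a_k\ \text{ on }q_{kk}=0 .
\]
All these numbers are near \(\frac14\).

Form the Wronskian three-form of the four periods on \(\C^6\), and divide it by the contraction of
\(d^6q\) with the three Euler fields. The quotient is a constant times a product of powers of the
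minors, with exponents at least \(b-1\). It is homogeneous of degree \(-4s-6\). Since
\[
   3(-s)+2\sum_k\bigl(a_k-s-\tfrac12\bigr)+\sum_k(s-a_k-1)=-4s-6,
\]
every exponent equals \(b-1\). Hence \(\psi_3\) is a unit, and \([\psi_0:\psi_1:\psi_2]\) is an
immersion of the divisor. This map is open and takes values in a hyperplane section of the closed
ball, so it takes values in the open ball. The metric therefore has cone angles \(2\pi b\).

If \(1,a_1,a_2,a_3\) are linearly independent over \(\Q\), then \(r=3\). By uniqueness, the family of
Theorem~A is then obtained by varying \(a\).

\subsection{They are not pulled back from Thurston's}
Suppose that such a metric equals \(f^*\omega_\mu\). The metric \(\omega_\mu\) is a cone metric on a GIT
compactification of \(M_{0,6}\) \cite{DM,Thurston}. Apply Section~\ref{ss:existence} to it, moving the
parabolic weights only within the smallest rational affine subspace that contains them. By uniqueness,
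the resulting metrics are of the form \(\omega_{\mu'}\), with \(\mu'\) in the smallest rational affine
subspace through \(\mu\). In particular they are \(G_\mu\)-invariant.

Pull back adapted frames by \(f\). Their growth exponents along a divisor of \(X\) are rational affine
functions of the weights. By our choice of subspace, any rational difference between two of these
exponents stays constant. Lemma~\ref{lem:normal} then shows that the \(f^*\omega_{\mu'}\) are cone
metrics along \(D\). Their angles fill a neighbourhood of \(\beta\) in a rational affine subspace, and
that subspace contains \(\beta+W\).

By uniqueness again, \(A_t=A^L_{\ell(t)}\) for an injective linear map \(\ell\). The Veronese surface
would thus be a linear section of the Segre variety \(\PP^1\times\PP^3\). Every morphism
\(\PP^2\to\PP^1\) is constant, so the surface would lie in a linear \(\PP^3\). This is absurd, as it
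spans \(\PP^5\).\qed

\end{document}
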